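\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools,geometry,hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IB}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiter\skal{\langle}{\rangle}

\title[Deterministic approximation of the volume of polytopes]{Higher order concentration and deterministic approximation of the volume of polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

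\begin{document}

\begin{abstract}
We give a deterministic algorithm which approximates the volume of any polytope in $\IR^n$ with polynomially many facets, up to an inverse polynomial relative error, in time $\exp(n^{3/4+o(1)})$. A second algorithm achieves the factor $e^{\eta n}$ in quasi-polynomial time for every fixed $\eta>0$. Both tasks require exponential time for convex bodies given by a membership oracle. The results apply in particular to the number of linear extensions of a partial order.

The proofs have two parts. Using concentration of measure of higher order, we show that noise of bounded independence suffices to run the Langevin algorithm for potentials with exponential walls, however many walls there are. We then bound the number of facets in general position that are close to a typical point of a polytope. This reduces the volume to subexponentially many integrals with such potentials.
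\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
The \emph{volume of a convex body} is the standard example of a quantity for which randomness helps. If the body is given by a membership oracle, Markov chains approximate its volume in polynomial time \cite{DFK91}, whereas every deterministic algorithm needs exponentially many queries \cite{Ele86,BF87}.

The lower bound does not apply to a polytope whose inequalities are part of the input. For such polytopes it is a long-standing problem whether the algorithm of Dyer, Frieze and Kannan can be derandomized, see for instance the introduction of \cite{CFGZZ24}. As far as we know, no deterministic algorithm with constant relative error and running time $2^{o(n)}$ was available, even for a linear number of facets. We give one for any polynomial number of facets. Whether polynomial time is possible remains open.

Our starting point is an idea which Sambale and Sinulis \cite{SS18} use for subgraph counts. Under a logarithmic Sobolev inequality, one may center a function around a suitable polynomial instead of its mean, and the remainder is then controlled by derivatives of higher order. We apply this, at an order of about $\log n$, to every intermediate variable of a sampling algorithm. The resulting polynomials almost solve the equations of the algorithm. This is a statement about finitely many moments of the noise, so it survives when the noise is replaced by a pseudorandom one.

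\subsection{The models}\label{subsec:models}
Throughout, $C$ denotes an absolute constant which may change from line to line, $\IB$ is the Euclidean unit ball, $P_F$ is the orthogonal projection onto a subspace $F$, and $g$ is a standard Gaussian vector. For tensors, $\abs{\cdot}$ is the Hilbert--Schmidt norm.

\subsubsection{Polytopes}
A polytope $K\subset\IR^n$ is a bounded set with nonempty interior, given by $m$ rational linear inequalities, which we call \emph{facets}. Note that $m\ge n+1$. We write $\skal{K}$ for the length of the input. If $\IB\subset K$, we use the representation
\begin{equation}\label{eq:K}
K=\{x: s_i(x)\ge0,\ i=1,\dots,m\},\qquad s_i(x)=1-\skal{a_i,x},\qquad \abs{a_i}\le1,
\end{equation}
and the gauge $\norm{x}_K=\max_i\skal{a_i,x}$. It satisfies $\norm{x}_K\le\abs{x}$ and $\int e^{-\norm{x}_K}dx=n!\vol K$.

\subsubsection{Order polytopes}
The order polytope of a partial order $\prec$ on $\{1,\dots,n\}$ consists of all $x\in[0,1]^n$ with $x_i\le x_j$ whenever $i\prec j$. It has at most $n^2+2n$ facets, and $n!$ times its volume is the number of linear extensions of $\prec$, see \cite{Sta86}.

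\subsubsection{Soft potentials}
Let $\kappa\ge1$ and $A\ge2$. We call $V:\IR^d\to\IR$ a \emph{$(\kappa,A)$-soft potential} if
\begin{equation}\label{eq:V}
V(x)=\tfrac12\abs{x}^2+\skal{c,x}+U(x),\qquad U(x)=\sum_{i=1}^m\exp(\skal{v_i,x}+b_i),
\end{equation}
where $\abs{v_i}\le\kappa$ for all $i$, and $d$, $m$, $\kappa$, $\abs{c}$ and $U(0)$ are at most $A$. Each exponential acts as a wall of steepness at most $\kappa$. The real parameters are assumed to be computable to any given precision in polynomial time, and we suppress this polynomial factor.

\subsection{Outline}
Section \ref{sec:volume} contains the results on volumes (Theorems \ref{thm:main} and \ref{thm:coarse}) and the integration theorem behind them (Theorem \ref{thm:soft}). The latter follows from the concentration results of Section \ref{sec:com}. In Section \ref{sec:facets} we study the facets close to a typical point. The proofs for Sections \ref{sec:volume} and \ref{sec:com} are given in Sections \ref{sec:proofvolume} and \ref{sec:proofcom}, respectively.

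\section{Volume approximation}\label{sec:volume}
The following theorem is our main result.

\begin{thm}\label{thm:main}
There is a deterministic algorithm which, given a polytope $K\subset\IR^n$ with $m$ facets and $\eps\in(0,1)$, outputs $\hat v$ with $\abs{\hat v-\vol K}\le\eps\vol K$ in time
\[
\exp\Big(n^{3/4}e^{C\sqrt{\ell\log\ell}}\Big)\skal{K}^C,\qquad \ell\coloneqq\log(16mn/\eps).
\]
If $m$, $1/\eps$ and $\skal{K}$ are polynomial in $n$, the running time is $\exp(n^{3/4+o(1)})$.
\end{thm}

The volume per dimension can be approximated much faster.

\begin{thm}\label{thm:coarse}
There is a deterministic algorithm which, given a polytope $K\subset\IR^n$ with $m$ facets and $\eta\in(0,1)$, outputs $\hat v$ with $e^{-\eta n}\le\hat v/\vol K\le e^{\eta n}$ in time $\exp(C\eta^{-4}\log^9(2mn))\skal{K}^C$.
\end{thm}

Applying both theorems to order polytopes gives the next statement.

\begin{cor}\label{cor:posets}
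The number of linear extensions of a partial order on $n$ elements can be approximated deterministically up to relative error $n^{-a}$ in time $\exp(n^{3/4+o(1)})$, for every fixed $a$. It can be approximated up to a factor $e^{\eta n}$ in time $\exp(C\eta^{-4}\log^9(2n))$.
\end{cor}

We now compare these results with earlier work.

Computing the volume exactly is $\#\mathrm P$-hard \cite{DF88}, even for order polytopes \cite{BW91}, and can be done in time $m^{O(n)}\skal{K}^C$ \cite{Las83}. In the oracle model, B\'ar\'any and F\"uredi \cite{BF88} showed that the factor $(1+\eta)^n$ requires $(1/\eta)^{\Omega(n)}$ deterministic queries. Dadush and Vempala \cite{DV13} gave a matching algorithm for symmetric bodies. Thus neither theorem has an analogue for oracles.

For explicit polytopes, the fast deterministic algorithms known to us either lose a factor exponential in the dimension, with a base bounded away from one, or need special structure. Barvinok and Rudelson \cite{BR24} approximate the volume of a section of the positive orthant of codimension $r$ within a factor $C^r$. Kahn and Kim \cite{KK95} obtain a factor $C^n$ for linear extensions. Small relative errors have been achieved for a cube cut by a halfspace \cite{LS14}, and for truncated relaxations of the independent set polytope \cite{GS23,BeR24}. Pseudorandom generators for intersections of halfspaces \cite{HKM12,CDS19} approximate Gaussian measures with an additive error, which gives no information on exponentially small volumes.

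Both algorithms reduce the volume to integrals of the following kind.

\begin{thm}\label{thm:soft}
There is a deterministic algorithm which, given a $(\kappa,A)$-soft potential $V$, computes $\log\int e^{-V}dx$ up to an additive error $1/A$ in time $\exp(C\kappa^2\log^6A)$.
\end{thm}

The running time depends on the steepness of a single wall, but not on the size of the Hessian of $V$, which is unbounded. This is what allows us to treat many more facets than dimensions. No sparsity of the $v_i$ is assumed either. By contrast, the derandomizations of Markov chain methods in \cite{FGWWY22,CFGZZ24} explore small neighborhoods in a graph of bounded degree.

\section{Concentration of measure and bounded independence}\label{sec:com}

\subsection{The proximal Langevin algorithm}
Let $V$ be a $(\kappa,A)$-soft potential, $h\in(0,1)$ and $T\in\mathbb N$. For a noise vector $\omega=(\omega_1,\dots,\omega_T)\in(\IR^d)^T$, define $Y_t=Y_t(\omega)$ by $Y_0=0$ and
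\begin{equation}\label{eq:scheme}
Y_t+h\nabla V(Y_t)=Y_{t-1}+\sqrt{2h}\,\omega_t,\qquad t=1,\dots,T.
\end{equation}
This is the implicit Euler scheme for the Langevin diffusion, see e.g.\ \cite{Wib19}. Since $\nabla^2V\succeq I$, the map $(\mathrm{id}+h\nabla V)^{-1}$ is smooth and $(1+h)^{-1}$-Lipschitz.

We say that a random vector $\xi$ \emph{matches $q$ moments} if $\IE p(\xi)=\IE p(g)$ for every polynomial $p$ of degree at most $q$.

\begin{thm}\label{thm:fool}
Let $k\ge2$ and $M\ge300\kappa^2k^3$ be integers. Let $\xi^1,\dots,\xi^M$ be independent random vectors in $(\IR^d)^T$, each matching $2k^2$ moments, and set $\omega=M^{-1/2}\sum_j\xi^j$. Then
\[
\abs{\IE\,U(Y_T(\omega))-\IE\,U(Y_T(g))}\le CMA^6T^3e^{-k}.
\]
\end{thm}

Sums of independent moment matching vectors were used by Kane \cite{Kan11} to fool polynomial threshold functions. The strategy of replacing one summand at a time, and of showing that a single summand causes only small fluctuations, appears in \cite{Kan11,OST20,KM22}. The use of polynomial approximations to fool a circuit goes back to work on bounded independence such as \cite{Bra10}. What we add is a way to pass through the $T$ nonlinear steps of \eqref{eq:scheme} without raising the degree.

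\subsection{The general results}
Theorem \ref{thm:fool} rests on two estimates. Let $\Pi=\Pi_k$ be the orthogonal projection, in $L^2$ of the standard Gaussian measure, onto the polynomials of degree less than $k$. It acts on vector-valued functions coordinatewise. Unless stated otherwise, $\norm{\cdot}_p$ refers to this measure.

\begin{proposition}\label{prop:center}
If $f$ is smooth and all its derivatives grow at most polynomially, then for $k\ge1$ and $p\ge2$
\[
\norm{f-\Pi_kf}_p\le p^{k/2}\,\norm[\big]{\abs{D^kf}}_p .
\]
\end{proposition}

This is the Gaussian counterpart of the centering in \cite[Theorems 3.2 and 3.7]{SS18}. It is essentially known, see \cite{AW15,BGS19}, and we include the short proof. The second estimate supplies the derivatives.

\begin{thm}\label{thm:derivatives}
Let $X_{t,i}(\omega)=\skal{v_i,Y_t(\omega)}+b_i$. Then $Y_t$ is a $1$-Lipschitz function of $\omega$, and for all $t$, $i$ and $\omega$
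\[
\sum_{j\ge1}\frac{\abs{D^jX_{t,i}(\omega)}}{j!\,(3\kappa)^j}\le\frac12 .
\]
\end{thm}

The bound is uniform in $d$, $m$, $h$ and $T$. It uses that the higher derivatives of a wall are dominated by its second derivative, a property familiar from convex optimization \cite{Bac10}.

\section{Facets close to a typical point}\label{sec:facets}
A typical point of a polytope can be close to a large number of facets, for example to many almost parallel ones. We show that it is not close to many facets in general position. Put $w\coloneqq\sqrt{2\log(2m)}$, and for $\lambda>0$ let
\begin{equation}\label{eq:delta}
\delta=\delta(\lambda)\coloneqq e^{-8\lambda-10}/(3w).
\end{equation}
We use the inequality of McMullen \cite{McM91} for the Wills functional, in the form given by Vitale \cite{Vit96}: for every compact convex set $Q\subset\IR^d$,
\begin{equation}\label{eq:wills}
(2\pi)^{-d/2}\int e^{-\dist(y,Q)^2/2}dy\le\exp\Big(\IE\max_{u\in Q}\skal{g,u}\Big).
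\end{equation}

\begin{lem}\label{lem:gauss}
Let $t_i(x)=\beta_i-\skal{u_i,x}$ be at most $m$ affine functions on $\IR^d$ with $\abs{u_i}\le1$, and let $G_S$ be the Gram matrix of $(u_i)_{i\in S}$. For $j\ge1$, let $\mathcal E$ be the set of all $x$ such that $t_i(x)\ge0$ for every $i$, and such that there is a set $S$ with
\[
\abs S=j,\qquad \max_{i\in S}t_i(x)\le\delta,\qquad \det G_S\ge e^{-2\lambda j}.
\]
Then $\IP(g\in\mathcal E)\le e^{-j}$.
\end{lem}

A union bound over $S$ would lose a factor $m^j$. That the loss should only involve $\sqrt{\log m}$ is suggested by Nazarov's bound on the Gaussian surface area of a polytope, see \cite{KOS08}.

\begin{proof}[Proof of Lemma \ref{lem:gauss}]
The function $\chi(t)=\lambda((3-t/\delta)_+^2-1)$ is convex, nonincreasing and differentiable, with $\chi(0)=8\lambda$, $\chi(\delta)=3\lambda$ and $\chi(2\delta)=0$. For all $S$ with $\det G_S>0$, including $S=\emptyset$, define the convex functions
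\[
f_S(x)=\log\det G_S+\sum_{i\in S}\chi(t_i(x)),\qquad f=\max_Sf_S .
\]
Let $S(x)$ be the first maximizer in some fixed order.

Fix $x\in\mathcal E$ and write $S=S(x)$. By the definition of $\mathcal E$ we have $f(x)\ge\lambda j$. Since $\det G_S\le1$ and $\chi(t_i(x))\le8\lambda$, it follows that
\[
\abs S\ge j/8,\qquad\det G_S\ge e^{-8\lambda\abs S}.
\]
Removing an index from $S$ does not decrease $\det G_S$. Hence maximality gives $\chi(t_i(x))\ge0$, that is $t_i(x)\in[0,2\delta]$, for all $i\in S$.

Now define a map on $\mathcal E$ by
\[
\mathcal T(x)=x+\frac{\delta}{6\lambda w}\nabla f_{S(x)}(x)=x+\frac1{3w}\sum_{i\in S(x)}\Big(3-\frac{t_i(x)}{\delta}\Big)u_i .
\]
As $\nabla f_{S(x)}(x)$ is a subgradient of $f$ at $x$, monotonicity shows that $\mathcal T$ is injective. Let $\mathcal E_r=\{x\in\mathcal E:\abs{S(x)}=r\}$. On each part of $\mathcal E_r$ where $S(x)=S$ is constant, $\mathcal T$ is affine with determinant
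\[
\det\Big(I+\frac{G_S}{3w\delta}\Big)\ge(3w\delta e^{8\lambda})^{-r}=e^{10r}.
\]
Moreover, $\mathcal T(x)-x$ lies in $Q_r\coloneqq(r/w)\conv\{\pm u_i\}$, so that $\abs x\ge\dist(\mathcal T(x),Q_r)$. We also have $\IE\max_{u\in Q_r}\skal{g,u}\le r$. A change of variables and \eqref{eq:wills} yield $\IP(g\in\mathcal E_r)\le e^{-10r}e^r$. Summing over $r\ge\lceil j/8\rceil$ proves the claim.
\end{proof}

\begin{proposition}\label{prop:facets}
Let $K$ be as in \eqref{eq:K}, let $F$ be a subspace, and let $\sigma,\theta>0$ and $j\ge1$. Let $\mathcal E$ be the set of all $x\in K$ for which there are $j$ facets such that
\begin{enumerate}
\item each of them satisfies $\abs{P_Fa_i}\le\theta$ and $s_i(x)\le\sigma\theta\delta$,
\item the vectors $P_Fa_i/\theta$ have Gram determinant at least $e^{-2\lambda j}$.
\end{enumerate}
Then $\vol\mathcal E\le2e^{\sigma wn-j}\vol K$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:facets}]
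Let $K'=(1+\sigma w)K$. For $x\in K$ we have $\IP(x-\sigma g\notin K')\le me^{-w^2/2}=1/2$. Integrating over $x\in\mathcal E$ gives
\[
\vol\mathcal E\le2\int_{K'}\IP(y+\sigma g\in\mathcal E)\,dy .
\]
Fix $y$ and condition on $P_{F^\perp}g$. Then Lemma \ref{lem:gauss} applies to the functions $s_i(y+\sigma g)/(\sigma\theta)$ of $P_Fg$, for those $i$ with $\abs{P_Fa_i}\le\theta$. Thus the integrand is at most $e^{-j}$. Finally, $\vol K'\le e^{\sigma wn}\vol K$.
\end{proof}

\section{Proofs of the volume results}\label{sec:proofvolume}
In this section we take Theorem \ref{thm:soft} for granted. A facet will be replaced by the wall
\[
\psi(t)=\exp(-\Lambda e^{-Lt}),\qquad\Lambda\coloneqq4n\ell,
\]
with $\ell$ as in Theorem \ref{thm:main} and a steepness $L\ge1$ to be chosen. Note that
\begin{equation}\label{eq:psi}
1-\psi(t)\le\Lambda e^{-Lt}\quad(t\in\IR),\qquad\psi(-t)\le e^{-\Lambda(1+t)}\quad(t\ge0).
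\end{equation}

\subsection{Round polytopes}
We call $K$ \emph{round} if $\IB\subset K\subset20n\IB$ and at least three quarters of the volume of $K$ lie in $20\sqrt n\,\IB$. We first prove Theorem \ref{thm:main} for round $K$. It suffices to achieve a relative error $C\eps$.

Choose $\lambda$ between $\sqrt{\ell\log\ell}$ and $\sqrt{\ell\log\ell}+1$ such that $\varphi\coloneqq e^{-\lambda}$ is a power of $1/2$. With $\delta$ from \eqref{eq:delta}, set
\[
R=\lceil2\ell/\lambda\rceil,\qquad\sigma=n^{-1/4},\qquad L=\frac{\log(m\Lambda/\eps)}{\sigma\delta}.
\]
Then $e^{-C\ell}\le\varphi^R\le\eps/(60n^2)$ and $L^2/\sigma\le n^{3/4}e^{C\lambda}$.

For each $x\in\IR^n$ we define a random procedure. It serves only to construct a partition of unity. The procedure maintains a subspace $F$, initially $\IR^n$. To \emph{pin} a vector $a$ means to replace $F$ by $F\cap a^\perp$.

\begin{itemize}
\item \emph{Phase $0$.} For $i=1,\dots,n$ independently, pin the coordinate vector $e_i$ with probability $1-\exp(-\sigma(1+x_i^2)/2)$.
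\item \emph{Phase $r=1,\dots,R$.} Go through the facets which have not been examined so far, in order. If $\abs{P_Fa_i}\le\varphi^r$ for the current $F$, skip the facet. Otherwise \emph{examine} it: \emph{decline} it with probability $\psi(s_i(x)/\varphi^{r-1})$, and pin $a_i$ if it is not declined.
\end{itemize}

Let $F_r$ be the subspace at the beginning of phase $r$. As the subspace only shrinks, a facet which has not been examined before phase $r$ satisfies
\begin{equation}\label{eq:unexamined}
\abs{P_{F_r}a_i}\le\varphi^{r-1}.
\end{equation}
Likewise, a facet which is never examined satisfies $\abs{P_Fa_i}\le\varphi^R$ for the final subspace.

A \emph{history} $H$ is a possible sequence of decisions. Which facet is examined next depends on the earlier decisions, but not otherwise on $x$. Therefore $H$ is determined by the set of pinned coordinates and facets, and it determines the final subspace $F_H$. The pinned vectors are linearly independent, so there are at most $(2m)^n$ histories. The probability $p_H(x)$ of $H$ is the product of the probabilities of its decisions, and
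\begin{equation}\label{eq:unity}
\sum_Hp_H(x)=1\qquad\text{for all }x\in\IR^n.
\end{equation}

\begin{lem}\label{lem:short}
There is a number $k_*\le n^{3/4}e^{C\lambda}$, computable from $n,m,\eps$, with the following property. If $x$ is uniformly distributed in $K$, then with probability at least $1-4\eps$ the procedure pins at most $k_*$ vectors.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:short}]
By Borell's lemma \cite{Bor74}, roundness implies that the fraction of $K$ outside $20t\sqrt n\,\IB$ is at most $3^{-(t+1)/2}$ for $t\ge1$. Hence $\abs x\le C\ell\sqrt n$ with probability at least $1-\eps$. For such $x$, the number of pins in phase $0$ is a sum of independent indicators with mean at most $C\ell^2\sigma n$. By Chernoff's bound it exceeds $k_0\coloneqq\lceil C\ell^2n^{3/4}\rceil$ with probability at most $\eps$.

By \eqref{eq:psi}, an examined facet with $s_i(x)/\varphi^{r-1}>\sigma\delta$ is pinned with probability at most $\eps/m$. Every facet is examined at most once. So with probability at least $1-\eps$, all facets pinned in any phase $r\ge1$ satisfy $s_i(x)\le\sigma\varphi^{r-1}\delta$. We assume this from now on.

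Define $j_r=\lceil C\ell k_{r-1}\rceil$ and $k_r=k_{r-1}+j_r$. Suppose that at most $k_{r-1}$ vectors were pinned before phase $r$, and that at least $j_r$ are pinned during it. Consider the first $j_r$ of these. By the rule for examining a facet, each of the vectors $P_{F_r}a_i/\varphi^{r-1}$ has distance more than $\varphi$ from the span of its predecessors. Their Gram determinant is therefore at least $e^{-2\lambda j_r}$. Together with \eqref{eq:unexamined}, this shows that $x$ lies in the set $\mathcal E$ of Proposition \ref{prop:facets} for $F=F_r$, $\theta=\varphi^{r-1}$ and $j=j_r$.

There are at most $(2m)^{k_{r-1}}$ possibilities for $F_r$. Since $k_{r-1}\ge\sigma n$, the probability of this event is at most
\[
2(2m)^{k_{r-1}}e^{\sigma wn-j_r}\le\eps/R ,
\]
provided the constant in $j_r$ is large enough. Sum over $r$ and take $k_*=k_R$. Then $k_*\le(C\ell)^{R+2}n^{3/4}\le n^{3/4}e^{C\lambda}$.
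\end{proof}

We call a history \emph{short} if it has at most $k_*$ pins. The next step is to discretize the pinned directions. Let $\mu=e^{-C_0\ell}$ with a large constant $C_0$. For each short $H$, choose a rational orthogonal basis of $F_H^\perp$ whose vectors have length between $\mu/2$ and $\mu$, and let $\Gamma_H$ be the lattice it generates. Define
\begin{equation}\label{eq:estimator}
v_*\coloneqq\sum_{H\text{ short}}\ \sum_{\substack{y\in\Gamma_H\\(y+F_H)\cap K\ne\emptyset}}\det(\Gamma_H)\int_{y+F_H}p_H ,
\end{equation}
where the integral is taken with respect to Lebesgue measure on the affine subspace.

\begin{lem}\label{lem:estimator}
We have $\abs{v_*-\vol K}\le C\eps\vol K$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:estimator}]
Given $H$ and $x$, let $x'$ arise from $x$ by rounding its component in $F_H^\perp$ to the nearest point of $\Gamma_H$. Then $\abs{x-x'}\le\sqrt n\mu\le\eps/n$, and
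\[
v_*=\sum_{H\text{ short}}\int p_H(x')\mathbf 1\{x'\in K+F_H\}\,dx .
\]
We claim that
\begin{equation}\label{eq:loglip}
e^{-\eps}\le p_H(x')/p_H(x)\le e^{\eps}\quad\text{if $x'\in2K$ and $x'$ satisfies all declined facets.}
\end{equation}
Indeed, the logarithms of $1-\exp(-\sigma(1+t^2)/2)$ and $1-\psi(t)$ are Lipschitz in $t$ with constants $1$ and $L$. The logarithm of $\psi$ is $e\Lambda L$-Lipschitz on $[-1/L,\infty)$, and for declined facets the argument of $\psi$ stays in this range along the segment $[x,x']$. The remaining factors $\exp(-\sigma(1+x_i^2)/2)$ have $Cn$-Lipschitz logarithms on this segment. Thus $\log p_H$ is $e^{C\ell}$-Lipschitz on it, and \eqref{eq:loglip} follows if $C_0$ is large.

\emph{Lower bound.} If $x\in(1-\eps/n)K$, then $x'\in K$ for every $H$. So \eqref{eq:loglip} and Lemma \ref{lem:short} give $v_*\ge e^{-\eps}(1-5\eps)\vol K$.

\emph{Upper bound.} Suppose that $x'-x_0\in F_H$ for some $x_0\in K$. Then $x'$ satisfies all pinned facets. A facet which is never examined satisfies
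\[
\skal{a_i,x'}\le1+\varphi^R\abs{x'-x_0}\le1+\frac{\eps}{3n}\big(\norm{x'}_K+1\big).
\]
Consequently, if $\norm{x'}_K>1+\eps/n$, the maximum defining $\norm{x'}_K$ is attained at a declined facet. We distinguish two cases.

If $x'$ satisfies all declined facets, then $x'\in(1+\eps/n)K$ and $x\in(1+2\eps/n)K$. By \eqref{eq:loglip} and \eqref{eq:unity}, these pairs $(H,x)$ contribute at most $e^{3\eps}\vol K$ to $v_*$.

If $x'$ violates a declined facet, \eqref{eq:psi} gives $p_H(x')\le e^{-\Lambda}$. If in addition $\norm{x'}_K\ge2$, it gives $p_H(x')\le e^{-\Lambda\norm{x'}_K}$. In either situation $p_H(x')\le e^{-\Lambda/4-\norm{x}_K}$. These pairs contribute at most $(2m)^ne^{-n\ell}\,n!\vol K\le\eps\vol K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for round polytopes]
It remains to evaluate \eqref{eq:estimator}. There are at most $(2m)^{k_*}$ short histories, and we list them by running through the possible sets of pins. For each of them, at most $(Cn/\mu)^{k_*}$ lattice points have to be considered. Linear programming decides whether $y+F_H$ meets $K$ and, if so, finds a point $x_0$ in the intersection.

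On $y+F_H$, the factors of $p_H$ which belong to pins are constant. So are the pinned coordinates, and hence the other factors from phase $0$ multiply to a constant times $e^{-\sigma\abs x^2/2}$. A facet declined in phase $r$ contributes $\exp(-\Lambda e^{-Ls_i(x)/\varphi^{r-1}})$. By \eqref{eq:unexamined}, the inner exponent has slope at most $L$ along $F_H$, and it is nonpositive at $x_0$.

Substituting $x=x_0+\sigma^{-1/2}z$ with $z\in F_H$, we see that $p_H$ is an explicit constant times $e^{-V(z)}$. Here $V$ is a $(\kappa,A)$-soft potential with $\kappa=L/\sqrt\sigma$ and $A=e^{C\ell}\ge1/\eps$. Theorem \ref{thm:soft} computes the integral up to a factor $e^{\pm\eps}$ in time $\exp(n^{3/4}e^{C\lambda})$. All terms of \eqref{eq:estimator} are positive, so we obtain $v_*$ up to a factor $e^{\pm C\eps}$ within the stated time.
\end{proof}

\subsection{General polytopes}
We make the polytope round by alternating between growing it and putting it into isotropic position, as is done in randomized volume algorithms (see \cite{LV06}). We use the following fact from \cite[Theorem 4.1]{KLS95}: a convex body whose uniform distribution has mean zero and identity covariance contains $\IB$ and is contained in $(n+1)\IB$.

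\begin{proof}[Proof of Theorem \ref{thm:main}]
By linear programming \cite{GLS88} we find a cube $Q\subset K$, with center $z$, whose dilation by $\exp(\skal{K}^C)$ contains $K$. Let
\[
K_j=K\cap\big(z+(1+\tfrac1{20n})^j(Q-z)\big).
\]
Then $K_0=Q$ and $K_J=K$ for some $J\le\skal{K}^C$. Moreover $K_j\subset K_{j+1}\subset z+(1+\frac1{20n})(K_j-z)$, so that $\vol K_j\ge e^{-1/20}\vol K_{j+1}$.

We compute, one after another, affine coordinates in which the uniform distribution on $K_j$ has a mean of norm at most $1/2$ and a covariance between $4I$ and $9I$. For $j=0$ this is explicit. Suppose it has been achieved for $K_j$. By the fact above, $\IB\subset K_{j+1}\subset8n\IB$. By Markov's inequality, at least $90$ percent of $K_j$, and hence at least $85$ percent of $K_{j+1}$, lie in $10\sqrt n\,\IB$. In particular $K_{j+1}$ is round, and its covariance is at least $3I$.

Let each of $\theta_1,\theta_2$ be either zero or one of the functions $x_i/(800n)$. The polytope
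\[
\{(x,y_1,y_2):x\in K_{j+1},\ -2\le y_1\le2+\theta_1(x),\ -2\le y_2\le2+\theta_2(x)\}
\]
is round in $\IR^{n+2}$, because $\abs{\theta_1},\abs{\theta_2}\le1/100$ on $K_{j+1}$. Its volume is $\int_{K_{j+1}}(4+\theta_1)(4+\theta_2)$. We compute all these volumes with relative error $(Cn)^{-C}$. This determines the mean and the covariance of $K_{j+1}$ accurately enough to find the next change of coordinates, with entries of $O(\log n)$ bits.

In the end $K$ is round, and one more call with error $\eps$ gives its volume. There are $\skal{K}^C$ calls in total. In each of them the input has length at most $\skal{K}^C$, and $\ell$ is larger by at most a constant factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coarse}]
Let $\ell=\log(16mn)$. It suffices to achieve the factor $e^{C\eta n}$ for $\eta\le1/2$. We may assume $\eta\ge\ell/n$, since otherwise the exact algorithm is fast enough.

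In polynomial time we find an inscribed ellipsoid whose volume is maximal up to a factor $1.1$, see \cite{KT93}. Choose coordinates in which it is $\IB$, and write the maximal ellipsoid as $z+D\IB$ with $D\succ0$. The average of the two ellipsoids lies in $K$, so $\det((I+D)/2)\le\det D\le1.1$. Thus the eigenvalues $\alpha$ of $D$ satisfy $\prod(1+\alpha)/(2\sqrt\alpha)\le\sqrt{1.1}$, which forces $D\preceq2I$.

By John's theorem \cite{Joh48}, there are at most $m$ unit vectors $u_i$ and weights $c_i\ge0$ with $\sum c_iu_i=0$ and $\sum c_iu_iu_i^\top=I$, such that $\skal{u_i,x}\le1$ on $D^{-1}(K-z)$. A point $x$ of this body equals $\sum c_i\skal{u_i,x}u_i$, and $\sum c_i\abs{\skal{u_i,x}}=2\sum c_i\skal{u_i,x}_+\le2n$. Hence
\[
K\subset z+4n\conv\{\pm Du_i/2\},\qquad\abs{Du_i/2}\le1,\qquad\abs z\le4n.
\]
Let $N=\lceil\eta n/\ell\rceil$. By Maurey's argument \cite{Pis81}, the average of $N$ suitably sampled vertices approximates any point of this convex hull. So $K$ is covered by $(2m)^N$ balls of radius $4n/\sqrt N$ with centers in $8n\IB$.

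Now take $L=\eta^{-1}\log(m\Lambda)$ and $\tau=\eta^2/\ell$, and define
\[
Z(y)=\int e^{-\tau\abs{x-y}^2/2}\prod_{i=1}^m\psi(s_i(x))\,dx .
\]
Outside $K$ the product is at most $e^{-\Lambda\norm{x}_K}$, so $Z(y)\le2\vol K$ for all $y$. On $(1-\eta)K$ the product is at least $1/e$. If $y$ is the center of the ball which covers the largest part of $(1-\eta)K$, we obtain
\[
Z(y)\ge e^{-1}e^{-8\tau n^2/N}(2m)^{-N}(1-\eta)^n\vol K\ge e^{-C\eta n}\vol K .
\]
It therefore suffices to find the maximum of $\log Z$ on $8n\IB$ up to an additive error $1$. By Pr\'ekopa's theorem $\log Z$ is concave, and its Hessian is at least $-\tau I$. Projected gradient ascent with finite differences thus needs $e^{C\ell}$ evaluations of accuracy $e^{-C\ell}$. Each is provided by Theorem \ref{thm:soft} with $\kappa^2=L^2/\tau\le C\eta^{-4}\ell^3$ and $A=e^{C\ell}$.
\end{proof}

\section{Proofs of the concentration of measure results}\label{sec:proofcom}
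We begin with two elementary bounds. Since $U$ is convex and $\abs{\nabla U}\le\kappa U$,
\begin{equation}\label{eq:Ulip}
\abs{U(x)-U(y)}\le\kappa\abs{x-y}\,(U(x)+U(y)).
\end{equation}
Next, $Y_t$ minimizes $V(y)+\abs{y-Y_{t-1}-\sqrt{2h}\,\omega_t}^2/(2h)$. Comparing with $y=Y_{t-1}$ gives $V(Y_t)\le V(Y_{t-1})+\abs{\omega_t}^2$. As $U\le V+\abs c^2/2$, we conclude that
\begin{equation}\label{eq:Ubound}
U(Y_t(\omega))\le2A^2+\abs\omega^2 .
\end{equation}

\subsection{Replacing the noise}

\begin{proof}[Proof of Theorem \ref{thm:fool}]
We replace the vectors $\xi^j$ by Gaussian ones, one at a time. Consider one such step and condition on the other summands. Then $\omega=\omega'+M^{-1/2}\xi$ with $\omega'$ fixed, and we regard $Y_t$ and $X_{t,i}$ as functions of $\xi$. Let
\[
W\coloneqq\norm[\big]{2A^2+\abs\omega^2}_2,\qquad\rho\coloneqq3\kappa M^{-1/2}\le k^{-3/2}/(2e).
\]
The value of $W$ is the same for Gaussian and for moment matching $\xi$.

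\emph{Step 1: one wall, Gaussian noise.} Fix $t$ and $i$, write $X=X_{t,i}$, and let $\bar X$ be its Gaussian mean. By Theorem \ref{thm:derivatives} and Fa\`a di Bruno's formula,
\[
\abs{D^jX}\le\tfrac12j!\rho^j,\qquad\abs{D^je^X}\le j!\rho^je^X\qquad(j\ge1).
\]
Put $\zeta=X-\bar X$ and $u=\Pi X-\bar X$. Since $\zeta$ is centered and $\rho$-Lipschitz, $\norm{e^{\abs\zeta}}_4\le C$. Proposition \ref{prop:center}, applied with orders $1$ and $k$, yields
\[
\norm\zeta_{4k}\le\frac1{2ek},\qquad\norm{\zeta-u}_{4k}\le(2k^{3/2}\rho)^k\le e^{-k},\qquad\norm{e^X-\Pi e^X}_2\le Ce^{\bar X-k}.
\]
In particular $\norm u_{4k}\le1/k$. Let $E(s)=\sum_{j<k}s^j/j!$. We have
\[
\abs{E(u)-E(\zeta)}\le\abs{u-\zeta}\,E(\abs u+\abs\zeta),\qquad\abs{E(\zeta)-e^\zeta}\le e^{\abs\zeta}\abs\zeta^k/k!,
\]
and $\norm{E(\abs u+\abs\zeta)}_4\le e^{2/k}$ by the triangle inequality. By H\"older's inequality, both differences have $L^2$ norm at most $Ce^{-k}$. Hence the polynomial $q\coloneqq e^{\bar X}E(u)-\Pi e^X$ satisfies
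\begin{equation}\label{eq:q}
\norm q_2\le Ce^{\bar X-k}.
\end{equation}

\emph{Step 2: moment matching noise.} From now on $\xi$ matches $2k^2$ moments. The polynomials $q^2$ and $u^{2k}$ have degree at most $2k^2$. Therefore \eqref{eq:q} remains valid under the law of $\xi$, and $\IP(\abs u>1)\le k^{-2k}$. Let $\mathcal G$ be the event that $\abs u\le1$ for all $t$ and $i$. Then $\IP(\mathcal G^c)\le CmTe^{-2k}$, and on $\mathcal G$ we have
\[
\abs{e^{\Pi X}-\Pi e^X}\le\abs q+e^{\bar X+1}/k!\,.
\]
By Jensen's inequality and \eqref{eq:Ubound}, $\sum_ie^{\bar X_{t,i}}\le W$ for each $t$. It follows that
\begin{equation}\label{eq:residual}
\mathcal R\coloneqq\sum_{t,i}\abs[\big]{e^{\Pi X_{t,i}}-\Pi e^{X_{t,i}}}\qquad\text{satisfies}\qquad\big(\IE\,\mathcal R^2\mathbf 1_{\mathcal G}\big)^{1/2}\le CTWe^{-k}.
\end{equation}

\emph{Step 3: stability.} Apply $\Pi$ to \eqref{eq:scheme}. Since $\omega_t$ is affine in $\xi$ and $\Pi X_{t,i}=\skal{v_i,\Pi Y_t}+b_i$, we obtain the identity
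\[
\Pi Y_t+h\nabla V(\Pi Y_t)=\Pi Y_{t-1}+\sqrt{2h}\,\omega_t+h\sum_i\big(e^{\Pi X_{t,i}}-\Pi e^{X_{t,i}}\big)v_i ,
\]
valid at every point. The map $(\mathrm{id}+h\nabla V)^{-1}$ is $1$-Lipschitz, so induction on $t$ gives $\abs{Y_T-\Pi Y_T}\le\kappa\mathcal R$.

Let $f=U(Y_T)$. Then $\abs{U(\Pi Y_T)-\Pi f}\le\mathcal R$, and on $\mathcal G$ we have $U(\Pi Y_T)\le eW$. By \eqref{eq:Ulip},
\[
\abs{f-\Pi f}\le\mathcal R\,\big(1+\kappa^2(f+eW)\big)\qquad\text{on }\mathcal G .
\]
Both $f$ and $\Pi f$ have second moment at most $W^2$ under the law of $\xi$. For $f$ this is \eqref{eq:Ubound}, and for $\Pi f$ it follows from moment matching and $\norm{\Pi f}_2\le\norm f_2$. Using the Cauchy--Schwarz inequality on $\mathcal G$ and on $\mathcal G^c$, together with \eqref{eq:residual}, we get
\[
\IE\abs{f(\xi)-\Pi f(\xi)}\le CA^2TW^2e^{-k}.
\]
Moreover, $\IE\,\Pi f(\xi)=\IE\,\Pi f(g)=\IE f(g)$. So the same bound holds for the error of this replacement step.

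Finally we average over $\omega'$. All summands match four moments, so $\IE W^2=\IE(2A^2+\abs g^2)^2\le CA^4T^2$. Summing over the $M$ steps finishes the proof.
\end{proof}

\subsection{Integration of soft potentials}
Let $\pi$ be the probability measure with density proportional to $e^{-V}$. Convexity gives $\int e^{(V-\min V)/2}d\pi\le2^d$, by dilating about the minimizer. Since $\min V\le A$ and $V(x)\ge\abs x^2/4-A^2+U(x)$, we deduce
\begin{equation}\label{eq:moments}
\norm{U}_{L^8(\pi)}+\norm[\big]{\abs x}_{L^8(\pi)}+\norm[\big]{\abs{\nabla V}}_{L^8(\pi)}\le A^C .
\end{equation}
The following estimate is obtained by the usual synchronous coupling.

\begin{lem}\label{lem:bias}
If $h\le1/e$ and $T=\lceil h^{-1}\log(1/h)\rceil$, then
\[
\abs[\Big]{\IE\,U(Y_T(g))-\int U\,d\pi}\le A^C\sqrt h\log(1/h).
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:bias}]
Let $\Xi$ be the stationary solution of $d\Xi_s=-\nabla V(\Xi_s)ds+\sqrt2\,dB_s$, and drive \eqref{eq:scheme} by $\omega_t=h^{-1/2}(B_{th}-B_{(t-1)h})$. By \eqref{eq:moments}, $\norm{\Xi_s-\Xi_{s'}}_8\le A^C\sqrt h$ for $\abs{s-s'}\le h$. As $\nabla^2V\preceq(1+\kappa^2U)I$ and $U$ is convex, H\"older's inequality gives $\norm{\nabla V(\Xi_s)-\nabla V(\Xi_{s'})}_4\le A^C\sqrt h$.

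Thus $(\Xi_{th})_t$ solves \eqref{eq:scheme} up to an error of $L^4$ norm at most $A^Ch^{3/2}$ in each step. By contraction, $\Delta\coloneqq\abs{Y_T-\Xi_{Th}}$ satisfies
\[
\norm\Delta_4\le A^C\big(\sqrt h+(1+h)^{-T}\big)\le A^C\sqrt h .
\]
On $\{\Delta\le1/\kappa\}$ we have $\abs{U(Y_T)-U(\Xi_{Th})}\le2\kappa\Delta U(\Xi_{Th})$, which contributes at most $A^C\sqrt h$. The complement has probability at most $A^Ch^2$. By \eqref{eq:Ubound} and \eqref{eq:moments}, $\norm{U(Y_T)+U(\Xi_{Th})}_4\le A^CT$. So by H\"older's inequality the complement contributes at most $A^CTh^{3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:soft}]
For $s\le0$, let $V_s$ be the potential with $e^sU$ in place of $U$. It is again $(\kappa,A)$-soft. Denote its integral by $Z_s$ and its Gibbs measure by $\pi_s$. Under the Gaussian measure $\pi_{-\infty}$, the mean of $U$ is at most $Ae^{2A^2}$. By Jensen's inequality, $\log Z_{-4A^2}$ is therefore within $1/(4A)$ of the explicit number $\log Z_{-\infty}$. Furthermore,
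\[
\frac d{ds}\log Z_s=-\int e^sU\,d\pi_s,\qquad\abs[\Big]{\frac{d^2}{ds^2}\log Z_s}\le A^C
\]
by \eqref{eq:moments}. Using a Riemann sum with $A^C$ terms, it suffices to compute $\int U\,d\pi$ up to an error $A^{-5}/100$ for a given $(\kappa,A)$-soft potential.

Choose $h=A^{-C_1}$, $T$ as in Lemma \ref{lem:bias}, $k=\lceil C_2\log A\rceil$ and $M=\lceil300\kappa^2k^3\rceil$. If first $C_1$ and then $C_2$ is taken large enough, the errors in Lemma \ref{lem:bias} and Theorem \ref{thm:fool} are as small a power of $1/A$ as we wish.

Let $b=\lceil C_3\log A\rceil$, where $2^b\ge dT$. Evaluating a random polynomial of degree less than $2k^2$ over the field with $2^b$ elements produces $2k^2$-wise independent uniform variables $N_1,\dots,N_{dT}\in\{0,\dots,2^b-1\}$ from $2k^2b$ random bits \cite{ABI86}. Let $\Phi$ be the Gaussian distribution function, let the $\vartheta_a$ be independent and uniform in $[0,1]$, and put
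\[
\xi_a=\Phi^{-1}\big(2^{-b}(N_a+\vartheta_a)\big),\qquad\hat\xi_a=\Phi^{-1}\big(2^{-b}(N_a+\tfrac12)\big).
\]
Then $\xi$ matches $2k^2$ moments, while $\hat\xi$ depends only on the random bits. We have $\abs{\hat\xi_a}\le C\sqrt b$. From $\abs{\Phi^{-1}(p)-\Phi^{-1}(p')}\le C\abs{\log(p/p')}$ for $p,p'\le1/2$ we also get $\IE\abs{\xi_a-\hat\xi_a}^2\le C2^{-b}$.

Form $\omega$ and $\hat\omega$ from $M$ independent copies of $(\xi,\hat\xi)$. By \eqref{eq:Ulip}, \eqref{eq:Ubound} and the Lipschitz property of $Y_T$,
\[
\IE\abs{U(Y_T(\omega))-U(Y_T(\hat\omega))}\le A^Cb\,2^{-b/2},
\]
where the exponent $C$ does not depend on $C_3$. This is negligible for large $C_3$.

The algorithm averages $U(Y_T(\hat\omega))$ over all $2^{2k^2bM}\le\exp(C\kappa^2\log^6A)$ choices of the bits. Each step of \eqref{eq:scheme} is a strongly convex minimization, which the ellipsoid method solves to accuracy $A^{-C}$ in time $A^C$ \cite{GLS88}. The steps are $1$-Lipschitz, so these rounding errors at most add up.
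\end{proof}

\subsection{Proofs of the general results}

\begin{proof}[Proof of Proposition \ref{prop:center}]
The Gaussian logarithmic Sobolev inequality implies
\[
\norm{F}_p^2\le\norm F_2^2+(p-2)\norm[\big]{\abs{\nabla F}}_p^2,
\]
see \cite{AS94}. Let $G$ be a tensor-valued function with mean zero. We take $F=\abs G$, use $\abs{\nabla\abs G}\le\abs{DG}$, and bound $\norm F_2$ by the Poincar\'e inequality in each coordinate. This gives $\norm{\abs G}_p\le\sqrt p\,\norm{\abs{DG}}_p$.

The function $f-\Pi_kf$ is orthogonal to all polynomials of degree less than $k$. Integration by parts shows that its derivatives of orders $0,\dots,k-1$ have mean zero. Apply the inequality to each of them in turn, and note that $D^k\Pi_kf=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:derivatives}]
Fix $\omega$ and put $w_{t,i}=e^{X_{t,i}(\omega)}$. For a sequence $y=(y_1,\dots,y_T)$ in $\IR^d$ define
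\[
\norm y_*^2=\max\Big\{\max_t\abs{y_t}^2,\ h\sum_{t,i}w_{t,i}\skal{v_i,y_t}^2\Big\}.
\]
Let $N_j$ be the smallest number such that $\norm{(D^jY_t[\Theta])_t}_*\le N_j\abs\Theta$ for all tensors $\Theta$ of order $j$. By duality,
\begin{equation}\label{eq:duality}
\abs{D^jX_{t,i}}\le\kappa N_j .
\end{equation}

Fix $\Theta$ and let $y_t=D^jY_t[\Theta]$, so that $y_0=0$. Differentiating \eqref{eq:scheme} $j$ times gives
\[
(1+h)y_t+h\sum_iw_{t,i}\big(\skal{v_i,y_t}+r_{t,i}\big)v_i=y_{t-1}+\mathbf 1_{\{j=1\}}\sqrt{2h}\,\Theta_t .
\]
Here $r_{t,i}=\sum_{\mathcal P}r_{t,i}^{\mathcal P}$, the sum runs over the partitions $\mathcal P$ of $\{1,\dots,j\}$ into at least two blocks, and
\[
r_{t,i}^{\mathcal P}=\skal[\Big]{\bigotimes_{I\in\mathcal P}D^{\abs I}X_{t,i},\,\Theta},
\]
where the factor belonging to $I$ is contracted with the indices of $\Theta$ in $I$. Take the inner product of the equation with $2y_t$ and use $2ab\le a^2+b^2$ three times. This leads to
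\[
\abs{y_t}^2+h\sum_iw_{t,i}\skal{v_i,y_t}^2\le\abs{y_{t-1}}^2+h\sum_iw_{t,i}r_{t,i}^2+\mathbf 1_{\{j=1\}}\abs{\Theta_t}^2 .
\]
Summing over $t$, we obtain $N_1\le1$, which is the Lipschitz property. For $j\ge2$ we obtain
\begin{equation}\label{eq:energy}
\norm y_*\le\sum_{\mathcal P}\Big(h\sum_{t,i}w_{t,i}\big(r_{t,i}^{\mathcal P}\big)^2\Big)^{1/2}.
\end{equation}

Let $\mathcal P=\{I_1,\dots,I_p\}$, and let $\Theta_\alpha$ be the tensors which arise from $\Theta$ by fixing the indices outside $I_1$. The Cauchy--Schwarz inequality in $\alpha$ and \eqref{eq:duality} give
\[
\big(r_{t,i}^{\mathcal P}\big)^2\le\prod_{a=2}^p\big(\kappa N_{\abs{I_a}}\big)^2\sum_\alpha\skal[\big]{v_i,D^{\abs{I_1}}Y_t[\Theta_\alpha]}^2 .
\]
Multiply by $hw_{t,i}$ and sum over $t$ and $i$. By the definition of $N_{\abs{I_1}}$, the last factor then becomes at most $N_{\abs{I_1}}^2\sum_\alpha\abs{\Theta_\alpha}^2=N_{\abs{I_1}}^2\abs\Theta^2$. Thus \eqref{eq:energy} yields
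\[
\kappa N_j\le\sum_{\mathcal P}\prod_{I\in\mathcal P}\kappa N_{\abs I}\qquad(j\ge2).
\]

Set $S_J=\sum_{j=1}^J\kappa N_j/(j!(3\kappa)^j)$ and $S_0=0$. By the exponential formula, the recursion implies
\[
S_J\le\tfrac13+e^{S_{J-1}}-1-S_{J-1}.
\]
Since $\frac13+e^{1/2}-\frac32<\frac12$, induction shows that $S_J\le1/2$ for all $J$. Together with \eqref{eq:duality}, this proves the theorem.
\end{proof}

\begin{thebibliography}{FGWWY22}
\bibitem[ABI86]{ABI86} N. Alon, L. Babai, A. Itai. A fast and simple randomized parallel algorithm for the maximal independent set problem. \emph{J. Algorithms} 7 (1986).
\bibitem[AS94]{AS94} S. Aida, D. Stroock. Moment estimates derived from Poincar\'e and logarithmic Sobolev inequalities. \emph{Math. Res. Lett.} 1 (1994).
\bibitem[AW15]{AW15} R. Adamczak, P. Wolff. Concentration inequalities for non-Lipschitz functions with bounded derivatives of higher order. \emph{Probab. Theory Related Fields} 162 (2015).
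\bibitem[Bac10]{Bac10} F. Bach. Self-concordant analysis for logistic regression. \emph{Electron. J. Stat.} 4 (2010).
\bibitem[BeR24]{BeR24} F. Bencs, G. Regts. Approximating the volume of a truncated relaxation of the independence polytope. Preprint, 2024.
\bibitem[BF87]{BF87} I. B\'ar\'any, Z. F\"uredi. Computing the volume is difficult. \emph{Discrete Comput. Geom.} 2 (1987).
\bibitem[BF88]{BF88} I. B\'ar\'any, Z. F\"uredi. Approximation of the sphere by polytopes having few vertices. \emph{Proc. Amer. Math. Soc.} 102 (1988).
\bibitem[BGS19]{BGS19} S. Bobkov, F. G\"otze, H. Sambale. Higher order concentration of measure. \emph{Commun. Contemp. Math.} 21 (2019).
\bibitem[Bor74]{Bor74} C. Borell. Convex measures on locally convex spaces. \emph{Ark. Mat.} 12 (1974).
\bibitem[BR24]{BR24} A. Barvinok, M. Rudelson. A quick estimate for the volume of a polyhedron. \emph{Israel J. Math.} 262 (2024).
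\bibitem[Bra10]{Bra10} M. Braverman. Polylogarithmic independence fools $\mathrm{AC}^0$ circuits. \emph{J. ACM} 57 (2010).
\bibitem[BW91]{BW91} G. Brightwell, P. Winkler. Counting linear extensions. \emph{Order} 8 (1991).
\bibitem[CDS19]{CDS19} E. Chattopadhyay, A. De, R. Servedio. Simple and efficient pseudorandom generators from Gaussian processes. \emph{CCC} 2019.
\bibitem[CFGZZ24]{CFGZZ24} X. Chen, W. Feng, H. Guo, X. Zhang, Z. Zou. Deterministic counting from coupling independence. arXiv:2410.23225.
\bibitem[DF88]{DF88} M. Dyer, A. Frieze. On the complexity of computing the volume of a polyhedron. \emph{SIAM J. Comput.} 17 (1988).
\bibitem[DFK91]{DFK91} M. Dyer, A. Frieze, R. Kannan. A random polynomial-time algorithm for approximating the volume of convex bodies. \emph{J. ACM} 38 (1991).
\bibitem[DV13]{DV13} D. Dadush, S. Vempala. Near-optimal deterministic algorithms for volume computation via M-ellipsoids. \emph{Proc. Natl. Acad. Sci. USA} 110 (2013).
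\bibitem[Ele86]{Ele86} G. Elekes. A geometric inequality and the complexity of computing volume. \emph{Discrete Comput. Geom.} 1 (1986).
\bibitem[FGWWY22]{FGWWY22} W. Feng, H. Guo, C. Wang, J. Wang, Y. Yin. Towards derandomising Markov chain Monte Carlo. arXiv:2211.03487.
\bibitem[GLS88]{GLS88} M. Gr\"otschel, L. Lov\'asz, A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem[GS23]{GS23} D. Gamarnik, D. Smedira. Computing the volume of a restricted independent set polytope deterministically. Preprint, 2023.
\bibitem[HKM12]{HKM12} P. Harsha, A. Klivans, R. Meka. An invariance principle for polytopes. \emph{J. ACM} 59 (2012).
\bibitem[Joh48]{Joh48} F. John. Extremum problems with inequalities as subsidiary conditions. In \emph{Studies and Essays Presented to R. Courant}, 1948.
\bibitem[Kan11]{Kan11} D. Kane. A small PRG for polynomial threshold functions of Gaussians. \emph{FOCS} 2011.
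\bibitem[KK95]{KK95} J. Kahn, J. H. Kim. Entropy and sorting. \emph{J. Comput. System Sci.} 51 (1995).
\bibitem[KLS95]{KLS95} R. Kannan, L. Lov\'asz, M. Simonovits. Isoperimetric problems for convex bodies and a localization lemma. \emph{Discrete Comput. Geom.} 13 (1995).
\bibitem[KM22]{KM22} Z. Kelley, R. Meka. Random restrictions and PRGs for PTFs in Gaussian space. \emph{CCC} 2022.
\bibitem[KOS08]{KOS08} A. Klivans, R. O'Donnell, R. Servedio. Learning geometric concepts via Gaussian surface area. \emph{FOCS} 2008.
\bibitem[KT93]{KT93} L. Khachiyan, M. Todd. On the complexity of approximating the maximal inscribed ellipsoid for a polytope. \emph{Math. Programming} 61 (1993).
\bibitem[Las83]{Las83} J. B. Lasserre. An analytical expression and an algorithm for the volume of a convex polyhedron in $\IR^n$. \emph{J. Optim. Theory Appl.} 39 (1983).
\bibitem[LS14]{LS14} J. Li, T. Shi. A fully polynomial-time approximation scheme for approximating a sum of random variables. \emph{Oper. Res. Lett.} 42 (2014).
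\bibitem[LV06]{LV06} L. Lov\'asz, S. Vempala. Simulated annealing in convex bodies and an $O^*(n^4)$ volume algorithm. \emph{J. Comput. System Sci.} 72 (2006).
\bibitem[McM91]{McM91} P. McMullen. Inequalities between intrinsic volumes. \emph{Monatsh. Math.} 111 (1991).
\bibitem[OST20]{OST20} R. O'Donnell, R. Servedio, L.-Y. Tan. Fooling Gaussian PTFs via local hyperconcentration. \emph{STOC} 2020.
\bibitem[Pis81]{Pis81} G. Pisier. Remarques sur un r\'esultat non publi\'e de B. Maurey. \emph{S\'eminaire d'Analyse Fonctionnelle}, \'Ecole Polytechnique, 1980--81.
\bibitem[SS18]{SS18} H. Sambale, A. Sinulis. Logarithmic Sobolev inequalities for finite spin systems and applications. arXiv:1807.07765.
\bibitem[Sta86]{Sta86} R. Stanley. Two poset polytopes. \emph{Discrete Comput. Geom.} 1 (1986).
\bibitem[Vit96]{Vit96} R. Vitale. The Wills functional and Gaussian processes. \emph{Ann. Probab.} 24 (1996).
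\bibitem[Wib19]{Wib19} A. Wibisono. Proximal Langevin algorithm: rapid convergence under isoperimetry. Preprint, 2019.
\end{thebibliography}

\end{document}
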